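\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\bk}{\mathbf{k}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}
\title{Pulsating motions in the $N$-body problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the final evolution of the Newtonian $N$-body problem. In a
non-oscillatory motion every mutual distance is bounded or grows like
$t^{2/3}$ or $t$, unless the motion belongs to an exceptional class which
Saari called pulsating. We prove that pulsating motions exist in the plane,
for every $N\ge5$ and an open set of masses. Three bodies form a bounded
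chaotic cluster, and the others recede from it and from each other at any
prescribed rate $R(t)$ with $|\dot R|\le cR^{-5/2}$. In particular bounded
clusters can separate like $t^\alpha$ for every $\alpha\in(0,2/7]$. This
range is sharp: the only other possible exponents are $2/3$ and $1$. The
cluster shadows a chain of collision arcs, and the arcs are chosen so that
its quadrupole moment steers the outer bodies.

\vskip 0.3cm
\noindent
{\bf keywords:} $N$-body problem, Final motions, Collision chains, Chaotic
motion.
\end{abstract}

\section{Introduction}
We consider $N$ point masses $M_1,\dots,M_N>0$ in the plane, which we identify
with $\C$. Their positions obey Newton's equations
\begin{equation}\label{newton}
\ddot x_i=\sum_{j\ne i}M_j\frac{x_j-x_i}{r_{ij}^3}\,,\qquad r_{ij}=|x_i-x_j|\,.
\end{equation}
Our subject is the growth of the distances $r_{ij}$ along solutions defined
for all $t\ge0$. We write $f\asymp g$ when $f/g$ lies between two positive
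constants for large $t$. For two bodies the distance is bounded, or
$\asymp t^{2/3}$, or $\asymp t$. The question is what else can happen when
there are more bodies.

For $N=3$ the answer is due to Chazy \cite{Ch}. The only new possibility is
an oscillatory motion, in which one body makes longer and longer excursions
and always comes back. Such motions were found by Sitnikov and Alekseev (see
\cite{Mo}), and they are now known in the planar problem for a wide range of
masses \cite{GMPS}.

For arbitrary $N$ the classification was carried out by Saari \cite{Sa},
after work of Pollard \cite{Po}. Saari calls a motion \emph{oscillatory} if,
for three of the bodies, $r_{ij}$ is unbounded and the ratio $r_{ij}/r_{jk}$
is unbounded without tending to infinity. He isolates a second exceptional
class, the \emph{pulsating} motions, and proves that outside these two classes
the system breaks into bounded clusters which separate like $t^{2/3}$ or like
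$t$. Thus a non-oscillatory solution in which some distance has any other order
of growth is pulsating; this is all that we use about the term. Marchal and
Saari \cite{MS} later proved that either $\max r_{ij}/t\to\infty$ (the
superhyperbolic case), or $x_i=A_it+O(t^{2/3})$ for all $i$. Their estimate
leaves room for growth slower than $t^{2/3}$.

Much has been done since to realise the items of this list. Oscillatory and
superhyperbolic motions are constructed in \cite{SX} and \cite{GHX}. Motions
with the rates $t$ and $t^{2/3}$ and prescribed asymptotic data are obtained in
\cite{MV}, \cite{PT} and, more recently, in \cite{BPT}, \cite{Wu}. In the
planetary problem, Clarke, Fejoz and Guardia \cite{CFG} found orbits along
which a semimajor axis drifts by a large but finite amount. To our knowledge no
example of a pulsating motion has been given, and it was not known whether
bounded clusters can separate like a power of $t$ other than $t^{2/3}$ or $t$.

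We construct such motions for every $N\ge5$, and we determine all the powers
that occur. In our solutions $N-3$ planets revolve around a bounded triple on
nearly circular orbits, some of them direct and some retrograde, so that their
total angular momentum almost vanishes. At distance $R$ the quadrupole of the
triple exerts a force of order $R^{-4}$ on a planet, whose speed is of order
$R^{-1/2}$. The energy of the planets, of order $-1/R$, can therefore change at
a rate $R^{-9/2}$. If this work always has the same sign, then
$\dot R\asymp R^{-5/2}$ and $R\asymp t^{2/7}$.

To give the work a sign we make the triple chaotic. It consists of a binary on
an eccentric orbit and of a very light comet, which bounces on the smaller
member of the binary near aphelion. Every bounce turns the ellipse of the
binary by about the same small angle, while the time until the next bounce can
be chosen freely from two values. So the ellipse can be made to linger in any
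direction, and the mean quadrupole becomes a control at our disposal.

Two known ideas enter the proof. The first is the construction of hyperbolic
sets by shadowing chains of collision arcs, due to Bolotin and MacKay
\cite{BM} and extended to the elliptic restricted problem by Bolotin
\cite{B1}, \cite{B2}. Other horseshoes for that problem are obtained in
\cite{HW}. We need the precession of the binary along the hyperbolic set, so we
construct a particular one in full. The second idea is to drive slow variables
by switching between fast hyperbolic motions. It underlies Mather's
acceleration theorem and its extensions \cite{BT}, \cite{GT}, \cite{BG}. Here
the driven system has several degrees of freedom and must be kept near a
periodic orbit for all time by a force that tends to zero. For this reason the
switching is decided by feedback.

The results are stated in Section~\ref{results}. In Section~\ref{outer} we find
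periodic orbits for the planets and show that a quadrupole controls them. In
Section~\ref{inner} we construct the chaotic triple. In Section~\ref{coupling}
we join the two systems and prove the existence theorem. The other exponents
are excluded in Appendix~\ref{app}.

\section{Definitions and main results}\label{results}
We say that a solution of (\ref{newton}) \emph{expands with exponent}
$\alpha>0$ if the bodies can be divided into at least two clusters in such a
way that $r_{ij}$ is bounded for bodies of the same cluster and
$r_{ij}\asymp t^\alpha$ for bodies of different clusters. A cluster may consist
of one body. The homothetic parabolic and hyperbolic solutions expand with
exponents $2/3$ and $1$.

We denote by $x_0$ the centre of mass of the first three bodies.

\begin{theorem}\label{main}
Let $N\ge5$. There is a non-empty open set of masses with the following
property. There exist constants $c,C>0$, $R_0\ge1$, $\omega\in\R$ and smooth
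$2\pi$-periodic functions $z_1,\dots,z_{N-3}:\R\to\C\setminus\{0\}$, with
$z_j(\tau)\ne z_l(\tau)$ for $j\ne l$, such that for every $C^1$ function
$R:[0,\infty)\to[R_0,\infty)$ with
\begin{equation}\label{speed}
|\dot R|\le cR^{-5/2}
\end{equation}
the system (\ref{newton}) has a collision-free solution satisfying, for all
$t\ge0$,
\begin{gather*}
C^{-1}\le r_{12},r_{13},r_{23}\le C\,,\\
\bigl|x_{3+j}(t)-x_0(t)-R(t)\,\ee^{\ii\omega\tau}z_j(\tau)\bigr|\le \frac{C}{R(t)}\,,
\qquad \tau=\int_0^tR^{-3/2}dt\,.
\end{gather*}
\end{theorem}

Every mutual distance of these solutions is $\asymp1$ or $\asymp R(t)$. If
$R\to\infty$, they are therefore not oscillatory. The function
$R=(R_0^{1/\alpha}+ct)^\alpha$ satisfies (\ref{speed}) when $0<\alpha\le2/7$,
and we obtain

\begin{corollary}\label{cor}
For $N\ge5$ and an open set of masses there exist pulsating motions. For every
$\alpha\in(0,2/7]$ there is one that expands with exponent $\alpha$.
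\end{corollary}

The growth can also be logarithmic, or as slow as one likes. It cannot be a
faster power.

\begin{theorem}\label{gap}
For any $N$, any masses and any dimension of space, if a solution expands with
exponent $\alpha$, then $\alpha\in(0,2/7]\cup\{2/3,1\}$.
\end{theorem}

So for the masses of Theorem~\ref{main} the set of exponents is exactly
$(0,2/7]\cup\{2/3,1\}$, and the power $-5/2$ in (\ref{speed}) cannot be
increased. We do not know whether pulsating motions exist for $N=4$.

We will use the following standard criterion (see \cite[Section 7.6]{He}, and
\cite{AMB} for its use with action functionals).

\begin{theorem}\label{criterion}
Let $\Lambda$ be a compact invariant set of a local diffeomorphism $P$. Suppose
that along each orbit $(p_n)_{n\in\Z}$ in $\Lambda$ the operator
$(\xi_n)\mapsto(\xi_{n+1}-DP(p_n)\xi_n)$ is invertible on bounded sequences,
and that the norm of the inverse is bounded independently of the orbit. Then
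$\Lambda$ is uniformly hyperbolic.
\end{theorem}

Throughout, $\langle u,v\rangle=\mathrm{Re}(\bar uv)$ and
$u\wedge v=\mathrm{Im}(\bar uv)$.

\section{Periodic orbits for the planets}\label{outer}
\subsection{Splitting of the equations}
Equations (\ref{newton}) are preserved if the masses are multiplied by a number
and the lengths by its cube root. Hence we may take
\[
M_1=1-\mu-\beta\,,\quad M_2=\mu\,,\quad M_3=\beta\,,\quad M_{3+j}=m_j\,.
\]
Put $\kappa=\mu(1-\mu)$ and $y_j=x_{3+j}-x_0$, and introduce the normalised
moments of the triple
\[
I=\frac1\kappa\sum_{i=1}^3M_i|x_i-x_0|^2\in\R\,,\qquad
Q=\frac1\kappa\sum_{i=1}^3M_i(x_i-x_0)^2\in\C\,.
\]
While the triple has bounded size, its potential at the point $x_0+y$ is
\[
V(y)=\frac1{|y|}+\kappa\,\Phi(y;I,Q)+O(|y|^{-4})\,,\qquad
\Phi=\frac{I}{4|y|^3}+\frac{3\,\mathrm{Re}(Q\bar y^2)}{4|y|^5}\,,
\]
and the expansion can be differentiated. The planets satisfy
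\begin{align*}
\ddot y_j&=\nabla V(y_j)+\sum_lm_l\nabla V(y_l)
+\sum_{l\ne j}m_l\frac{y_l-y_j}{|y_l-y_j|^3}\\
&=F_j(y)+\kappa\,G_j(y)(I,Q)+\cdots\,.
\end{align*}
Here $\ddot y=F(y)$ is the problem in which the triple is replaced by a unit
mass. The term $G_j=\nabla\Phi(y_j)+\sum_lm_l\nabla\Phi(y_l)$ is linear in
$(I,Q)$ and homogeneous of degree $-4$ in $y$.

Given $R(t)$ and $\omega$, set
\[
y=R\,\ee^{\ii\omega\tau}z\,,\quad \dot y=R^{-1/2}\ee^{\ii\omega\tau}v\,,\quad
d\tau=R^{-3/2}dt\,,\quad w=(z,v)\,.
\]
A prime will denote $d/d\tau$ in this section and in differential equations
for $w$ and $\xi$. As long as $w$ stays in a compact set without collisions,
\begin{equation}\label{scaled}
w'=f(w)+\delta\,g(w)(I,\ee^{-2\ii\omega\tau}Q)+\gamma\,Dw+O(R^{-3})\,,
\end{equation}
where $\delta=\kappa R^{-2}$, $\gamma=R^{1/2}\dot R$ and
\[
f(w)=(v-\ii\omega z,\,F(z)-\ii\omega v)\,,\quad g(w)=(0,G(z))\,,\quad
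Dw=(-z,v/2)\,.
\]
The total angular momentum about the barycentre is the sum of the internal
angular momentum of the triple and of $R^{1/2}\mathcal J(w)$, where
\[
\mathcal J(w)=\sum m_j\,z_j\wedge v_j
-\frac{(\sum m_jz_j)\wedge(\sum m_jv_j)}{1+\sum m_j}\,.
\]

\subsection{Periodic orbits and their controllability}
\begin{proposition}\label{planets}
Let $N\ge5$. For $m=(m_1,\dots,m_{N-3})$ in a non-empty open set there are
$\omega\in\R$ and a collision-free $2\pi$-periodic solution $W_0$ of $w'=f(w)$
with the following properties, where $\mathcal A(\tau)=Df(W_0(\tau))$.
\begin{itemize}
\item[i)] $\mathcal J(W_0)=0$.
\item[ii)] The equation $\xi'=\mathcal A\xi+g(W_0)(1,0)$ has a $2\pi$-periodic
solution $W_1$.
\item[iii)] There is a linear map $\xi_0\mapsto\mathcal L\xi_0$, with values in
the smooth complex functions compactly supported in $(\pi,2\pi)$, such that the
solution of
\[
\xi'=\mathcal A\xi+g(W_0)\bigl(0,(\mathcal L\xi_0)(\tau)\bigr)\,,\qquad
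\xi(0)=\xi_0\,,
\]
vanishes at $\tau=2\pi$.
\end{itemize}
All these objects depend continuously on $m$.
\end{proposition}
\begin{proof}
We use Poincar\'e's continuation of circular orbits. Fix an irrational number
$\omega_0$ and distinct integers $l_j$ such that the numbers
$\nu_j=\omega_0+l_j$ are not all of the same sign. For $m=0$ and
$\omega=\omega_0$ we have the solution $z_j=a_j\ee^{\ii l_j\tau}$, with
distinct radii $a_j=|\nu_j|^{-2/3}$. In polar coordinates
$(\varrho_j,\varphi_j)$ the solutions of its linearised equation are
\begin{equation}\label{jacobi}
\frac{\delta\varrho_j}{a_j}=A_j-\mathrm{Re}(C_j\ee^{\ii\nu_j\tau})\,,\qquad
\delta\varphi_j=B_j-\tfrac32A_j\nu_j\tau+2\,\mathrm{Im}(C_j\ee^{\ii\nu_j\tau})\,,
\end{equation}
with $A_j,B_j\in\R$ and $C_j\in\C$.

Regard $\delta$ as a constant. The system $w'=f(w)+\delta g(w)(1,0)$ is
reversible with respect to $(z,v)\mapsto(\bar z,-\bar v)$, so a solution which
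lies on the fixed set of this involution at $\tau=0$ and $\tau=\pi$ is
$2\pi$-periodic. A variation (\ref{jacobi}) is tangent to the fixed set when
$\delta\varphi_j=\delta\varrho_j'=0$. At $\tau=0$ this gives $B_j=0$ and
$C_j\in\R$. At $\tau=\pi$ it then gives $C_j\sin\nu_j\pi=0$, hence $C_j=0$ and
$A_j=0$. By the implicit function theorem there is a family of $2\pi$-periodic
solutions $W(\tau;m,\omega,\delta)$, smooth in the parameters near
$(0,\omega_0,0)$. We take $W_0=W$ and $W_1=\partial_\delta W$ at $\delta=0$.
This proves ii).

Write $m=\varepsilon\bar m$. The function $\mathcal J(W_0)/\varepsilon$ is
smooth, and at $\varepsilon=0$ it equals
\[
\sum\bar m_j\,\mathrm{sgn}(\omega+l_j)\,|\omega+l_j|^{-1/3}\,.
\]
This vanishes at $\omega_0$ for some $\bar m$ with positive entries, and its
derivative in $\omega$ is negative. So i) determines $\omega$ for all nearby
$\bar m$ and all small $\varepsilon$.

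For iii), let $\Psi(\tau)$ be the fundamental matrix of $\xi'=\mathcal A\xi$
with $\Psi(0)=\mathrm{Id}$, and let $B(\tau)$ be the real linear map
$Q\mapsto\Psi^{-1}g(W_0)(0,Q)$. Choose a bump function $\phi\ge0$, not zero,
supported in $(\pi,2\pi)$. If the matrix $\mathcal G=\int\phi BB^Td\tau$ is
invertible, we can take $\mathcal L\xi_0=-\phi B^T\mathcal G^{-1}\xi_0$.
Invertibility is an open condition, so it suffices to check it for $m=0$,
$\omega=\omega_0$.

Let $\psi\in\ker\mathcal G$, so that $\psi^TB=0$ on an interval. The linearised
system is Hamiltonian, hence $\psi^T\Psi^{-1}$ is the symplectic product with a
solution (\ref{jacobi}). The condition becomes
$\sum_j\langle\delta z_j,\nabla\Phi(z_j;0,Q)\rangle=0$ for all $Q$. In other
words, the variation of $\sum_j\varrho_j^{-3}\ee^{-2\ii\varphi_j}$ vanishes on
the interval:
\[
\sum_ja_j^{-3}\ee^{-2\ii\nu_j\tau}\Bigl(3A_j+2\ii B_j-3\ii A_j\nu_j\tau
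+\tfrac12C_j\ee^{\ii\nu_j\tau}-\tfrac72\bar C_j\ee^{-\ii\nu_j\tau}\Bigr)=0\,.
\]
Since $\omega_0$ is irrational, the frequencies $\nu_j,2\nu_j,3\nu_j$ are all
distinct. Therefore $A_j=B_j=C_j=0$ for every $j$, and $\psi=0$.
\end{proof}

\section{Construction of the chaotic triple}\label{inner}
In this section the triple is isolated. In the variables $b=x_2-x_1$,
$q=x_3-x_1$ and $\rho=q-b$ its equations are
\begin{align}
\ddot b&=-\frac b{|b|^3}+\beta\Bigl(\frac\rho{|\rho|^3}-\frac q{|q|^3}
+\frac b{|b|^3}\Bigr)\,,\label{binary}\\
\ddot q&=-(1-\mu)\frac q{|q|^3}-\mu\frac\rho{|\rho|^3}-\mu\frac b{|b|^3}\,.
\label{comet}
\end{align}
Until Subsection~\ref{precession} we put $\beta=0$. We take for $b(t)$ the
direct Kepler motion with semimajor axis $1$ and eccentricity $1/2$, at
aphelion for $t=0$. It has period $2\pi$, and
\[
b(0)=3/2\,,\qquad \dot b(0)=\ii/\sqrt3\,.
\]

\subsection{Collision chains}
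First let $\mu=0$. Our collision arcs are long, almost radial Kepler arcs which
leave $b$ near its aphelion and return to it many periods later.

\begin{lemma}\label{arcs}
For $x_-,x_+$ near $3/2$ and $T$ large there is a solution of
$\ddot q=-q/|q|^3$ going from $x_-$ to $x_+$ in time $T$, along which $|q|$
first increases and then decreases. Its ends are not conjugate. Its initial and
final velocities are smooth functions of $(x_-,x_+,T^{-1/3})$ up to
$T^{-1/3}=0$, where they are respectively
\[
\frac{\sqrt2}{\bar Y_-}\,\frac{Y_-+Y_+}{|Y_-+Y_+|}\,,\qquad
-\frac{\sqrt2}{\bar Y_+}\,\frac{Y_-+Y_+}{|Y_-+Y_+|}\,,\qquad Y_\pm=\sqrt{x_\pm}\,.
\]
\end{lemma}
\begin{proof}
Use the Levi-Civita variables $q=Y^2$, $dt=|Y|^2d\sigma$, at energy
$-2\Omega^2$. Then
\[
Y_{\sigma\sigma}=-\Omega^2Y\,,\qquad 2|Y_\sigma|^2+2\Omega^2|Y|^2=1\,,\qquad
\dot q=2Y_\sigma/\bar Y\,.
\]
The solution of the first equation which goes from $Y_-$ to $Y_+$ in time
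$\pi/\Omega-\sigma_0$ has initial and final derivatives
\[
\frac{\Omega\,(Y_++Y_-\cos\Omega\sigma_0)}{\sin\Omega\sigma_0}\,,\qquad
-\frac{\Omega\,(Y_-+Y_+\cos\Omega\sigma_0)}{\sin\Omega\sigma_0}\,.
\]
For $\Omega=0$ the second equation gives $\sigma_0=\sqrt2\,|Y_-+Y_+|$, and for
small $\Omega$ it determines $\sigma_0$ as a smooth function of
$(Y_\pm,\Omega)$. The flight time is the Kepler period $\pi/(4\Omega^3)$ minus
the integral of $|Y|^2$ over the omitted interval of length $\sigma_0$, which is
smooth and positive. Hence $\Omega$ is a smooth function of $(Y_\pm,T^{-1/3})$,
vanishing with $T^{-1/3}$. This gives the velocities.

The arc starts outwards, ends inwards and lasts less than a period, so it
contains one apocentre and no pericentre. The initial velocity is a smooth
function of the final position, so the ends are not conjugate.
\end{proof}

Fix a large integer $K$ and a sequence $\bk=(k_n)\in\{K,2K\}^\Z$. Given small
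numbers $s_n$, join $b(s_n)$ to $b(s_{n+1})$ by the arc of Lemma~\ref{arcs}
with $T=2\pi k_n+s_{n+1}-s_n$. Since $|b|\le3/2$ and the radial speed at both
ends is close to $2/\sqrt3$, the arc meets the moving point $b$ only at its
ends. Let $V_n^-$ and $V_n^+$ be the values of $\dot\rho$ just before and just
after the $n$-th collision. The arcs form a \emph{collision chain} if
\begin{equation}\label{chain}
|V_n^+|^2-|V_n^-|^2=0\qquad\text{for all }n\,.
\end{equation}

\begin{lemma}\label{chains}
If $K$ is large, for every $\bk$ the equations (\ref{chain}) have a unique
solution $(s_n)$ in a fixed small ball of $\ell^\infty$. Their linearisation
has an inverse bounded uniformly in $\bk$. As $K\to\infty$, uniformly in $\bk$
and $n$,
\[
s_n\to0\,,\qquad V_n^\pm\to V_*^\pm=(\pm2-\ii)/\sqrt3\,.
\]
\end{lemma}
\begin{proof}
Put $Y(s)=\sqrt{b(s)}$, so that $\dot b=2Y\dot Y$. By Lemma~\ref{arcs}, as
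$K\to\infty$ the left side of (\ref{chain}) converges in $C^2$, uniformly in
$\bk$, to
\[
-4\sqrt2\,\frac{\partial}{\partial s_n}
\Bigl(|Y(s_{n-1})+Y(s_n)|+|Y(s_n)+Y(s_{n+1})|\Bigr)\,.
\]
At aphelion $d^2|b|/dt^2=-2/9$ and the angular velocity is $2/(3\sqrt3)$. Hence
\[
Y(s)=\sqrt{3/2}\,\Bigl(1+\frac{\ii s}{\sqrt{27}}-\frac{s^2}{18}+O(s^3)\Bigr)
\]
and, up to cubic terms,
\[
|Y(s)+Y(\tilde s)|=\sqrt{3/2}\,\Bigl(2-\frac{s^2+\tilde s^2}{18}
+\frac{(s+\tilde s)^2}{108}\Bigr)\,.
\]
So the limit equations have the solution $s_n=0$, and their linearisation is a
nonzero multiple of $s_{n-1}-10s_n+s_{n+1}$. This operator is invertible on
$\ell^\infty$, and the implicit function theorem applies.
\end{proof}

Note that $V_*^+\ne\pm V_*^-$: the chain changes direction at every collision.

\subsection{Passage near collision}
For $\mu>0$ equation (\ref{comet}) reads
\[
\ddot\rho=\mathcal N(\rho)+(1-\mu)Z(\rho,t)\,,\qquad
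\mathcal N(\rho)=-\mu\frac{\rho}{|\rho|^3}\,,\qquad
Z=\frac b{|b|^3}-\frac{b+\rho}{|b+\rho|^3}\,.
\]
The term $Z$ is smooth near $\rho=0$, and $Z(0,t)=0$.

Let $\Sigma$ be a small neighbourhood of $p_*=(0,V_*^-,V_*^+)$ in the
four-dimensional manifold of triples $p=(s,V^-,V^+)$ with $|V^+|=|V^-|$. For
$p\in\Sigma$ there is a unique hyperbola $X(\sigma)$, solving
$X_{\sigma\sigma}=-X/|X|^3$, with pericentre at $\sigma=0$ and velocities
$V^\pm$ at $\sigma=\pm\infty$. We associate to $p$ the solution with
\begin{equation}\label{section}
\rho(s)=\mu X(0)\,,\qquad\dot\rho(s)=X_\sigma(0)\,.
\end{equation}
For small $\mu$ this identifies $\Sigma$ with an open piece of the section
$\langle\rho,\dot\rho\rangle=0$ of the extended phase space, transverse to the
flow. Let $\hat\rho^\pm$ be the solutions of $\ddot\rho=Z(\rho,t)$ with
$\rho(s)=0$, $\dot\rho(s)=V^\pm$.

\begin{lemma}\label{passage}
There is $d>0$ such that, for small $\mu$, the solution (\ref{section}) has no
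collision for $|t-s|\le d$. As $\mu\to0$, its position and velocity at
$t=s\pm d$ converge to those of $\hat\rho^\pm$, in the $C^1$ norm with respect
to $p$. Moreover, for every smooth function $\Gamma(t)$, uniformly in $p$,
\begin{equation}\label{impulse}
\int_s^{s\pm d}\langle\Gamma,\mathcal N(\rho)\rangle\,dt\ \to\
\langle\Gamma(s),V^\pm-X_\sigma(0)\rangle\,.
\end{equation}
\end{lemma}
\begin{proof}
We treat the upper sign. Put $\sigma=t-s\in[0,d]$ and
$\varepsilon=\mu\log(1/\mu)$, and let $\partial$ be a derivative in $p$ at
fixed $\sigma$. The parametrisation of the hyperbola by the hyperbolic anomaly
shows that $\rho_0=\mu X(\sigma/\mu)$ satisfies
\[
C^{-1}(\mu+\sigma)\le|\rho_0|\,,\qquad |\partial\rho_0|\le C(\mu+\sigma)\,,
\]
and that $\rho_0-V^+\sigma$, $\dot\rho_0(d)-V^+$ and their
$\partial$-derivatives are $O(\varepsilon)$. Write
$\hat\rho^+=V^+\sigma+\rho_1$. Since $Z(0,t)=0$, both $\rho_1$ and
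$\partial\rho_1$ are $O(\sigma^3)$. Take $d$ so small that
$|\rho_1|\le|\rho_0|/4$.

The function $\rho_0+\rho_1$ has the initial data (\ref{section}). It solves
the equation up to the error
\[
\mathcal N(\rho_0)-\mathcal N(\rho_0+\rho_1)+Z(\hat\rho^+,t)
-(1-\mu)Z(\rho_0+\rho_1,t)\,.
\]
This error and its $\partial$-derivative are $O(\varepsilon)$, because
$|D^j\mathcal N|\le C\mu(\mu+\sigma)^{-2-j}$ in the region concerned. Therefore
$\rho_2=\rho-\rho_0-\rho_1$ has zero initial data and, while
$|\rho_2|\le|\rho_0|/4$,
\begin{equation}\label{gronwall}
|\ddot\rho_2|\le h(\sigma)|\rho_2|+C\varepsilon\,,\qquad
h=C+C\mu(\mu+\sigma)^{-3}\,.
\end{equation}
We have $|\rho_2(\sigma)|\le\sigma\max_{[0,\sigma]}|\dot\rho_2|$, and
$\int_0^d\sigma h\,d\sigma$ is bounded independently of $\mu$. Gronwall's
inequality gives $|\dot\rho_2|\le C\varepsilon\sigma$ and
$|\rho_2|\le C\varepsilon\sigma^2$, so the estimate holds on all of $[0,d]$.

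The function $\partial\rho_2$ also has zero initial data and satisfies
(\ref{gronwall}), since the additional term in its equation is at most
$C\mu(\mu+\sigma)^{-3}|\rho_2|+C|\rho_2|\le C\varepsilon$. This proves the $C^1$
convergence. Finally $\mathcal N(\rho)=\ddot\rho_0+O(\varepsilon)$ and
$\int_0^d\sigma|\ddot\rho_0|\,d\sigma=O(\varepsilon)$, which gives
(\ref{impulse}).
\end{proof}

\subsection{The hyperbolic set}
\begin{proposition}\label{horseshoe}
Let $\eta>0$. If $K$ is large, and then $\mu$ is small, there are a continuous
map $\bk\mapsto p(\bk)$ from $\{K,2K\}^\Z$ onto a set $\Lambda\subset\Sigma$,
and a smooth return map $P$ of (\ref{comet}) defined near $\Lambda$, such that:
\begin{itemize}
\item[i)] $P(p(\bk))=p(\bk')$, where $k'_n=k_{n+1}$;
\item[ii)] the return time of $p(\bk)$ differs from $2\pi k_0$ by less than
$\eta$, and there is no collision before the return;
\item[iii)] $\Lambda$ is uniformly hyperbolic.
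\end{itemize}
\end{proposition}
\begin{proof}
For $k\in\{K,2K\}$ let $S_k^\pm(p)$ be the value of $(q,\dot q)$ at time
$\pm\pi k$ on the solution (\ref{section}). For $\mu=0$ use $\hat\rho^\pm$
instead. A sequence $(p_n)$ gives a solution with the prescribed returns if
\begin{equation}\label{matching}
S^+_{k_n}(p_n)-S^-_{k_n}(p_{n+1})=0\qquad\text{for all }n\,.
\end{equation}
For $\mu=0$ the chain of Lemma~\ref{chains} is a solution,
$p_n=(s_n,V_n^-,V_n^+)$. Away from their ends the arcs avoid both
singularities. So by Lemma~\ref{passage} the maps $S_k^\pm$ converge in $C^1$,
as $\mu\to0$, near the compact sets of values at which the chains evaluate
them.

Consider the linearisation of (\ref{matching}) at $\mu=0$, with a bounded right
side. The ends of the arcs are not conjugate, so the $n$-th equation determines
$\delta V_n^+$ and $\delta V_{n+1}^-$ in terms of $\delta s_n$,
$\delta s_{n+1}$ and the right side. Substituting in the linearised constraint
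$|V_n^+|^2=|V_n^-|^2$, we obtain the linearisation of (\ref{chain}) with a
bounded right side. By Lemma~\ref{chains}, the linearisation of
(\ref{matching}) has an inverse on $\ell^\infty$, bounded uniformly in $\bk$.

The contraction principle now gives, for small $\mu$ and every $\bk$, a unique
solution of (\ref{matching}) near the chain. It converges to the chain
uniformly as $\mu\to0$, and its linearisation still has a uniformly bounded
inverse. Put $p(\bk)=p_0$. Uniqueness gives equivariance under the shift and,
by compactness, continuity in the product topology. The parts of $\Lambda$ with
$k_0=K$ and $k_0=2K$ are disjoint, because only in the first case is the comet
near $b$ around the time $2\pi K$. So $P$ is well defined near $\Lambda$, and
i) and ii) hold.

For fixed $\mu>0$ the maps $S_k^\pm$ are local diffeomorphisms, and
$S_k^-\circ P=S_k^+$. Hence the linearisation of (\ref{matching}) is
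$-DS^-_{k_n}\,(\delta p_{n+1}-DP\,\delta p_n)$, and Theorem~\ref{criterion}
gives iii).
\end{proof}

\subsection{Precession of the binary}\label{precession}
We now allow $\beta>0$. Let $a,e$ be the osculating semimajor axis and
eccentricity of $b$, let $\theta$ be the argument of its aphelion, and let $s$
be its mean anomaly counted from the aphelion. On the section
$\langle\rho,\dot\rho\rangle=0$ we use the coordinates $(p,a,e,\theta)$, where
$p\in\Sigma$ is defined by (\ref{section}) from $s$ and
$\ee^{-\ii\theta}(\rho,\dot\rho)$.

For fixed $K$ and $\mu$, the return map is defined for $p$ near $\Lambda$,
$(a,e)$ near $(1,1/2)$ and small $\beta$. It is smooth in all these variables
and commutes with translations of $\theta$. For $\beta=0$ it has the form
$(P_{a,e}(p),a,e,\theta)$, with $P_{1,1/2}=P$. In particular the increment of
$\theta$ in one return is $\beta\vartheta(p,a,e)+O(\beta^2)$, for a smooth
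function $\vartheta$.

\begin{lemma}\label{turn}
If $K$ is large, and then $\mu$ is small, we have
$|\mu\vartheta(p,1,1/2)+4|<\eta$ for all $p\in\Lambda$.
\end{lemma}
\begin{proof}
Let $\Gamma(t)$ be the gradient of $\theta$ with respect to $\dot b$ along the
unperturbed ellipse. By (\ref{binary}), integrating from one passage to the
next,
\[
\mu\vartheta=-\int\langle\Gamma,\mathcal N(\rho)\rangle\,dt+O(\mu)\,.
\]
The part of the integral at time distance more than $d$ from the two passages
is $O(\mu)$. So by (\ref{impulse}) the right side converges uniformly, as
$\mu\to0$, to
\[
-\langle\Gamma(s_0),V_0^+-X_{0,\sigma}(0)\rangle
-\langle\Gamma(s_1),X_{1,\sigma}(0)-V_1^-\rangle\,,
\]
where $X_0$, $X_1$ are the hyperbolas of the two collisions of the chain. As
$K\to\infty$ both collisions tend to $p_*$, and the expression tends to
\[
-\langle\Gamma(0),V_*^+-V_*^-\rangle=-\frac4{\sqrt3}\,\langle\Gamma(0),1\rangle\,.
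\]
The vector $e\,\ee^{\ii\theta}$ equals $b/|b|+\ii(b\wedge\dot b)\dot b$. A real
increment of $\dot b$ at aphelion does not change $b\wedge\dot b=\sqrt3/2$.
Hence $\langle\Gamma(0),1\rangle=(\sqrt3/2)/e=\sqrt3$.
\end{proof}

For $\beta=0$ we have $I=|b|^2$ and $Q=b^2$. Their averages over a Kepler
period are $a^2(1+3e^2/2)$ and $\frac52a^2e^2\ee^{2\ii\theta}$. For
$(a,e)=(1,1/2)$ they are
\begin{equation}\label{means}
\bar I=11/8\qquad\text{and}\qquad \tfrac58\,\ee^{2\ii\theta}\,.
\end{equation}

\section{Choice of the itinerary}\label{coupling}
We return to the full problem. Fix $m$ as in Proposition~\ref{planets}. The
parameters will be chosen in the order
\[
\eta\,;\qquad K\,;\qquad \mu\,;\qquad \chi,\ r,\ \ell,\ \varepsilon_0\,;\qquad
\beta\,;\qquad R_0\,.
\]
The constants $C,C_0,C_1$ and those in $O(\eta)$ depend only on $m$. Constants
$C'$ may also depend on $K$, $\mu$ and $\chi$. We write $o(1)$ for a quantity
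which is arbitrarily small, uniformly in time and in the function $R$, if
$\beta$ is small and then $R_0$ is large.

We take $c=\eta\kappa$ in (\ref{speed}), so that $|\gamma|\le\eta\delta$. The
deviation of the planets from their intended motion is measured by
\[
\xi=\frac{w-W_0(\tau)}{\delta}-\bar I\,W_1(\tau)\,.
\]
Since $\delta'=-2\gamma\delta$, equation (\ref{scaled}) gives
\begin{equation}\label{xi}
\xi'=\mathcal A\xi+g(W_0)\bigl(I-\bar I,\ \ee^{-2\ii\omega\tau}Q\bigr)
+\frac\gamma\delta\,DW_0+o(1)\,,
\end{equation}
as long as $|\xi|\le2$ and the triple stays near the motions of
Section~\ref{inner}. Along those motions $|I|,|Q|\le C$, because
$(I,Q)=(|b|^2,b^2)+o(1)$.

\subsection{Unstable discs}
Let $\mathcal T$ be the return map of the $N$-body flow to the section
$\langle\rho,\dot\rho\rangle=0$. We write its points as $(p,\zeta)$, with
$\zeta=(a,e,\theta,t,y,\dot y)$. Call $\zeta$ \emph{admissible} if
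\[
|\xi|\le1\,,\qquad |a-1|+|e-1/2|\le\varepsilon_0\,.
\]
In this case the planets are at distances of order $R$ from the triple and from
each other, and $\dot y=O(R^{-1/2})$. They add terms $O(R^{-3})$ to
(\ref{binary}) and (\ref{comet}). These terms, the accelerations of the planets,
and their first derivatives are $o(1)$. Hence, for $p$ near $\Lambda$ and
$\zeta$ admissible, $\mathcal T$ differs by $o(1)$ in the $C^1$ norm from the
map
\begin{equation}\label{model}
(p,a,e,\theta,t,y,\dot y)\mapsto
(P_{a,e}(p),\,a,\,e,\,\theta,\,t+T,\,y+T\dot y,\,\dot y)\,,
\end{equation}
where $T=T(p,a,e)$ is the return time for $\beta=0$.

Take continuous norms adapted to the hyperbolic splitting of $\Lambda$. Near
$\hat p\in\Lambda$ write $p=\hat p+p^u+p^s$ according to the splitting at
$\hat p$. On the remaining variables use the norm
\[
\|\delta\zeta\|=\max\bigl(\chi^{-1}|\delta a|,\ \chi^{-1}|\delta e|,\
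|\delta\theta|,\ \chi|\delta t|,\ \chi|\delta y|,\ |\delta\dot y|\bigr)\,,
\]
and on products use the maximum norm. In these norms the derivative of
(\ref{model}) is within $C'\chi+o(1)$ of the block diagonal matrix
$(DP_{a,e},\mathrm{Id})$, where this $C'$ does not depend on $\chi$.

It follows that there is $\lambda<1$ with the following property. Put
$\epsilon=(1-\lambda)/4$. Choose $\chi$ small, then $r\le\eta$ small, then an
integer $\ell$ large and $\varepsilon_0$ small. Let $\hat p=p(\bk)$ and
$\hat p_+=p(\bk^+)$, where $k_n^+=k_{n+1}$ for all $n<\ell$, so that $\hat p_+$
is very close to $P(\hat p)$. Then, in the charts at $\hat p$ and $\hat p_+$,
\begin{equation}\label{blocks}
\mathcal T(p^u,p^s,\zeta)=(\mathsf Up^u,\mathsf Sp^s,\zeta)+\mathcal E\,,\qquad
\|\mathsf U^{-1}\|,\|\mathsf S\|\le\lambda\,,\qquad \|D\mathcal E\|\le\epsilon\,,
\end{equation}
for $|p^u|,|p^s|\le r$ and $\zeta$ admissible. Moreover the $p$-components of
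$\mathcal E(0,0,\zeta)$ have norm at most $\epsilon r$.

We also take $r$ and $\varepsilon_0$ so small that the estimates of
Section~\ref{inner} persist on this domain. Put $\Delta=4\beta/\mu$. By
Proposition~\ref{horseshoe}, Lemma~\ref{turn} and (\ref{means}), a return from
$(p,\zeta)$ to $(p_+,\zeta_+)$ satisfies
\begin{equation}\label{step}
\begin{gathered}
\theta_+-\theta=-\Delta\,(1+O(\eta))\,,\qquad t_+-t=2\pi k_0\,(1+O(\eta))\,,\\
\int_t^{t_+}(I,Q)\,dt=2\pi k_0\Bigl(\bigl(\bar I,\tfrac58\ee^{2\ii\theta}\bigr)
+O(\eta)\Bigr)\,.
\end{gathered}
\end{equation}
For the first relation we use that $R_0$ is chosen after $\beta$, so that the
contribution $O(R^{-3})$ of the planets is negligible compared with $\Delta$.

A \emph{disc at} $\hat p$ is the graph of a $C^1$ map $p^u\mapsto(p^s,\zeta)$,
defined for $|p^u|\le r$, with Lipschitz constant at most $1$ and
$|p^s|\le r$. Its \emph{centre} is the point with $p^u=0$.

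\begin{lemma}\label{discs}
If all points of a disc at $\hat p$ have admissible $\zeta$, its image under
$\mathcal T$ contains a disc at $\hat p_+$. On the new disc $\mathcal T^{-1}$
contracts distances by the factor $\lambda_1=\lambda/(1-\lambda\epsilon)<1$.
\end{lemma}
\begin{proof}
On the disc, (\ref{blocks}) gives $p^u_+=\mathsf Up^u+E(p^u)$, where $E$ has
Lipschitz constant at most $\epsilon$ and $|E|\le2\epsilon r$. Since
$\lambda(1+2\epsilon)\le1$, for $|p_+^u|\le r$ the map
$p^u\mapsto\mathsf U^{-1}(p^u_+-E(p^u))$ is a contraction of the ball of radius
$r$. Its fixed point is a $C^1$ function of $p_+^u$ with Lipschitz constant at
most $\lambda_1$. So $(p^s_+,\zeta_+)$ is a function of $p^u_+$ with Lipschitz
constant at most $(1+\epsilon)\lambda_1\le1$. Finally
$|p_+^s|\le(\lambda+2\epsilon)r\le r$.
\end{proof}

\subsection{Steering the quadrupole}
By (\ref{step}) the ellipse makes about half a turn in
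$L=\lfloor\pi/\Delta\rfloor$ returns, whatever the symbols are. We use the long
arcs when it points in a chosen direction.

\begin{lemma}\label{words}
If $\Delta$ is small enough, depending on $\eta$, then for all $\theta\in\R$
and $U\in\C$ with $|U|\le1/8$ there is a word $(h_1,\dots,h_L)\in\{K,2K\}^L$
such that
\[
\Bigl|\frac58\,\frac{\sum_lh_l\,\ee^{2\ii(\theta-l\Delta)}}{\sum_lh_l}-U\Bigr|
\le\eta\,.
\]
\end{lemma}
\begin{proof}
We have $\frac58\cdot\frac2{3\pi}>\frac18$. So we can write
$U=\frac58\ee^{\ii\psi}\sin\varphi/(\pi+\varphi)$ with $0\le\varphi\le\pi/2$.
Take $h_l=2K$ when $2(\theta-l\Delta)$ is within $\varphi$ of $\psi$ modulo
$2\pi$, and $h_l=K$ otherwise. The two sums, multiplied by $2\Delta/K$, are
Riemann sums equal to $2\ee^{\ii\psi}\sin\varphi$ and $2\pi+2\varphi$, up to
$O(\Delta)$.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}
Let $R(t)$ satisfy (\ref{speed}). We construct together the symbols $k_n$, a
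control function $u(\tau)$, and discs
$\mathcal D_{n+1}\subset\mathcal T(\mathcal D_n)$, $n\ge0$. The disc
$\mathcal D_n$ is at the point $\hat p_n\in\Lambda$ whose $j$-th symbol is
$k_{n+j}$ for $j\le\ell$ and $K$ for $j>\ell$.

To start, put $k_n=K$ for $n\le\ell$. Let $\mathcal D_0$ be the disc on which
$p^s=0$, $(a,e,\theta,t)=(1,1/2,0,0)$, and $(y,\dot y)$ is the constant value
for which $\xi=0$.

An \emph{orbit of stage $n$} is a solution on $[0,t_n]$ whose successive
passages through the section, at times $0=t_0<\dots<t_n$, lie in
$\mathcal D_0,\dots,\mathcal D_n$. The \emph{central} one ends at the centre of
$\mathcal D_n$; we denote its final coordinates by $\hat\theta_n$ and
$\hat t_n$. By Lemma~\ref{discs}, the $i$-th passages of two orbits of stage $n$
are at distance at most
\begin{equation}\label{past}
2r\lambda_1^{\,n-i}\,,\qquad 0\le i\le n\,.
\end{equation}

\medskip\noindent\emph{The rules.} At stage $n$ we do the following.
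\begin{itemize}
\item[a)] If $n$ is the first stage at which $\tau(\hat t_n)\ge2\pi j+\pi/2$,
let $\hat\xi_j$ be the value of $\xi$ at $\tau=2\pi j$ on the central orbit.
Put $u(2\pi j+\tau)=(\mathcal L\hat\xi_j)(\tau)$ for $0\le\tau\le2\pi$.
\item[b)] If $n$ is a multiple of $L$, let $k_{n+\ell+1},\dots,k_{n+\ell+L}$ be
the word of Lemma~\ref{words} for $\theta=\hat\theta_n$ and
$U=\ee^{2\ii\omega\tau}u(\tau)$, with $\tau=\tau(\hat t_n)$.
\item[c)] Obtain $\mathcal D_{n+1}$ from $\mathcal D_n$ by Lemma~\ref{discs}.
\end{itemize}
The function $u$ vanishes on every interval $[2\pi j,2\pi j+\pi]$. So after
step a) it is known at least up to $\tau(\hat t_n)+\pi/2$.

We prove by induction that, for a suitable $C_1$, every orbit of stage $n$
satisfies
\begin{equation}\label{claim}
|\xi|\le1\ \text{ on }[0,t_n]\,,\qquad
|\xi(2\pi j)|\le C_1\eta\ \text{ whenever }2\pi j\le\tau(t_n)\,.
\end{equation}
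This is clear for $n=0$. Assume it up to stage $n$. Then
$|\hat\xi_j|\le C_1\eta$ for the values already defined. For small $\eta$ it
follows that $|u|,|u'|\le1/8$, so step b) is possible.

\medskip\noindent\emph{Admissibility.} To carry out step c) we must bound
$(a,e)$ on $\mathcal D_n$. In the barycentric frame the total energy and
angular momentum are
\[
-\frac\kappa{2a}+O(\beta)+O(R^{-1})\,,\qquad
\kappa\sqrt{a(1-e^2)}+O(\beta)+R^{1/2}\mathcal J(w)\,,
\]
with constants depending on $K$ and $\mu$. These formulae apply at the $n$-th
passage, since $(a,e)$ has changed by $o(1)$ since the previous one. By
Proposition~\ref{planets} i) and (\ref{claim}), $\mathcal J(w)=O(R^{-2})$.
Comparing the conserved values at the times $0$ and $t_n$, we get
$|a-1|+|e-1/2|=o(1)$, uniformly in $n$. Thus $\mathcal D_n$ is admissible, and
$\mathcal D_{n+1}$ exists.

\medskip\noindent\emph{Averaging.} Consider an orbit of stage $n+1$. Its last
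return takes a time $o(1)$ in the variable $\tau$, so $|\xi|\le2$ along the
whole orbit and (\ref{xi}) holds. Let $\theta_i$ be the value of $\theta$ at its
$i$-th passage. Take a complete block of $L$ returns, whose symbols were chosen
at a stage $i$. By (\ref{past}), $|\theta_i-\hat\theta_i|\le2\eta$. Since
$L\Delta\le\pi$ and $\ell\Delta=o(1)$, the first relation of (\ref{step}) gives
\[
\theta_{i+\ell+l}=\hat\theta_i-l\Delta+O(\eta)\,,\qquad 1\le l\le L\,.
\]
By the other two relations and Lemma~\ref{words}, the time average of $(I,Q)$
over the block is $(\bar I,U)+O(\eta)$.

The time from $\hat t_i$ to the end of the block is bounded independently of
$R_0$. During this time $\tau$ varies by $o(1)$, and $d\tau/dt$ by a factor
$1+o(1)$. Hence the average of $(I-\bar I,\ \ee^{-2\ii\omega\tau}Q-u)$ over the
block, with respect to $\tau$, is $O(\eta)$. The first $\ell+1$ returns and
incomplete blocks contribute $o(1)$ to integrals in $\tau$. Variation of
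constants in (\ref{xi}) therefore gives, for $0\le\tau\le2\pi$ and as far as the
orbit is defined,
\begin{equation}\label{duhamel}
\Bigl|\xi(2\pi j+\tau)-\Psi(\tau)\Bigl(\xi(2\pi j)
+\int_0^\tau B(\sigma)\,u(2\pi j+\sigma)\,d\sigma\Bigr)\Bigr|\le C_0\eta\,.
\end{equation}
Here $\Psi$ and $B$ are as in the proof of Proposition~\ref{planets}. The
constant $C_0$ depends neither on $j$ nor on $C_1$, since we have used only the
bounds $|u|,|u'|\le1/8$ and $|\gamma|\le\eta\delta$.

\medskip\noindent\emph{Closing the induction.} Suppose that the orbit reaches
$\tau=2\pi(j+1)$. For $\tau=2\pi$ the inner bracket in (\ref{duhamel}) equals
$\xi(2\pi j)-\hat\xi_j$, by the definition of $\mathcal L$. We claim that this
difference is $o(1)$.

Let $i$ be the stage at which $\hat\xi_j$ was defined. Our orbit restricts to an
orbit of stage $i$. In one period of $\tau$ the function $R$ changes by a factor
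$1+o(1)$, and the return times are at most $C'$. So there are at least
$R^{3/2}/C'$ returns between the instant $\tau=2\pi j$ and the $i$-th passage.
By (\ref{past}), at a passage adjacent to that instant our orbit and the central
orbit of stage $i$ differ by at most $C'\lambda_1^{R^{3/2}/C'}$ in all
coordinates, including $t$. The same bound, with another $C'$, holds for
$(y,\dot y)$ at the instant $\tau=2\pi j$ itself. Passing to $\xi$ multiplies it
by at most $C'R^{5/2}$, and the claim follows.

Thus $|\xi(2\pi(j+1))|\le C_1\eta$ with $C_1=C_0+1$. At intermediate times
(\ref{duhamel}) gives $|\xi|\le C\eta\le1$, if $\eta$ is small. This proves
(\ref{claim}) at stage $n+1$. All the conditions imposed on $\eta$ depend only
on $m$.

\medskip\noindent\emph{Conclusion.} The initial points of the orbits of stage
$n$ form a decreasing sequence of non-empty compact subsets of $\mathcal D_0$. A
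point of their intersection gives a solution defined for all $t\ge0$. Along it
the triple stays close, up to rotation, to the compact collision-free set of
motions of Proposition~\ref{horseshoe}. Hence $r_{12},r_{13},r_{23}$ are bounded
above and below. Moreover $|\xi|\le1$, so $w-W_0=O(R^{-2})$. This is the
estimate of the theorem, with $z$ the position component of $W_0$.

The objects of Proposition~\ref{planets} depend continuously on $m$. The set
$\Lambda$, its splitting and the return map depend continuously on $\mu>0$. So
the smallness condition on $\beta$ is locally uniform in $(m,\mu)$, and the
parameters $(m,\mu,\beta)$ obtained contain an open set. Restoring the total
mass of the triple by scaling, we obtain an open set of $(M_1,\dots,M_N)$.
\qed

\appendix
\section{The possible exponents}\label{app}
We prove Theorem~\ref{gap}. Suppose that a solution expands with exponent
$\alpha>2/7$, and put the barycentre at the origin. Let $\mathsf M_a$ and $c_a$
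be the masses and the centres of mass of the clusters. Set
\[
K_0=\tfrac12\sum\mathsf M_a|\dot c_a|^2\,,\quad
U_0=\sum_{a<b}\frac{\mathsf M_a\mathsf M_b}{|c_a-c_b|}\,,\quad
I_0=\sum\mathsf M_a|c_a|^2\,,\quad h=K_0-U_0\,.
\]
Then $U_0\asymp t^{-\alpha}$ and $I_0\asymp t^{2\alpha}$. Expand the force
between two clusters about their centres of mass. The linear terms cancel and
the clusters are bounded, so
$\mathsf M_a\ddot c_a=\nabla_aU_0+O(t^{-4\alpha})$. Consequently
\begin{equation}\label{LJ}
|\dot h|\le Ct^{-4\alpha}(h+U_0)^{1/2}\,,\qquad
\ddot I_0=4h+2U_0+O(t^{-3\alpha})\,.
\end{equation}
Since $4\alpha>1$, the first relation shows that $h$ is bounded and has a limit
$h_\infty$. Since $h\ge-U_0$, we have $h_\infty\ge0$. If $h_\infty>0$, the
second relation gives $I_0\asymp t^2$, and $\alpha=1$.

Let $h_\infty=0$, and put $H(t)=\sup_{s\ge t}|h(s)|$. Integrating the first
relation of (\ref{LJ}) up to infinity, we find
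$H\le C(t^{1-4\alpha}H^{1/2}+t^{1-9\alpha/2})$. Hence
\[
H\le C\,(t^{2-8\alpha}+t^{1-9\alpha/2})\,.
\]
Both exponents are smaller than $-\alpha$ precisely because $\alpha>2/7$. So
$h=o(U_0)$ and $\ddot I_0\asymp t^{-\alpha}$. In particular $I_0=o(t^2)$, which
forces $\alpha<1$. Two integrations now give $I_0\asymp t^{2-\alpha}$.
Therefore $2\alpha=2-\alpha$, that is, $\alpha=2/3$. \qed

\begin{thebibliography}{99}
\bibitem{AMB} S.~Aubry, R.~S.~MacKay, C.~Baesens, Equivalence of uniform
hyperbolicity for symplectic twist maps and phonon gap for Frenkel--Kontorova
models, \emph{Physica D} 56 (1992), 123--134.
\bibitem{BPT} D.~Berti, D.~Polimeni, S.~Terracini, Expansive solutions and the
boundary at infinity for the homogeneous $N$-body problem, arXiv:2604.14948.
\bibitem{B1} S.~Bolotin, Shadowing chains of collision orbits, \emph{Discrete
Contin. Dyn. Syst.} 14 (2006), 235--260.
\bibitem{B2} S.~Bolotin, Symbolic dynamics of almost collision orbits and skew
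products of symplectic maps, \emph{Nonlinearity} 19 (2006), 2041--2063.
\bibitem{BM} S.~Bolotin, R.~S.~MacKay, Periodic and chaotic trajectories of the
second species for the $n$-centre problem, \emph{Celestial Mech. Dynam.
Astronom.} 77 (2000), 49--75.
\bibitem{BT} S.~Bolotin, D.~Treschev, Unbounded growth of energy in
nonautonomous Hamiltonian systems, \emph{Nonlinearity} 12 (1999), 365--388.
\bibitem{BG} N.~Br\"annstr\"om, V.~Gelfreich, Drift of slow variables in
slow-fast Hamiltonian systems, \emph{Physica D} 237 (2008), 2913--2921.
\bibitem{Ch} J.~Chazy, Sur l'allure du mouvement dans le probl\`eme des trois
corps quand le temps cro\^{\i}t ind\'efiniment, \emph{Ann. Sci. \'Ecole Norm.
Sup.} 39 (1922), 29--130.
\bibitem{CFG} A.~Clarke, J.~Fejoz, M.~Guardia, A counterexample to the theorem
of Laplace--Lagrange on the stability of semimajor axes, \emph{Arch. Ration.
Mech. Anal.} 248 (2024).
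\bibitem{GT} V.~Gelfreich, D.~Turaev, Unbounded energy growth in Hamiltonian
systems with a slowly varying parameter, \emph{Comm. Math. Phys.} 283 (2008),
769--794.
\bibitem{GHX} J.~Gerver, G.~Huang, J.~Xue, A new mechanism for noncollision
singularities, preprint, 2022.
\bibitem{GMPS} M.~Guardia, P.~Mart\'{\i}n, J.~Paradela, T.~M.~Seara, Hyperbolic
dynamics and oscillatory motions in the 3 body problem, arXiv:2207.14351.
\bibitem{He} D.~Henry, \emph{Geometric Theory of Semilinear Parabolic
Equations}, Lecture Notes in Math. 840, Springer, 1981.
\bibitem{HW} X.~Hu, L.~Wu, Hyperbolic horseshoes in the planar elliptic
restricted three-body problem for all positive primary masses and
eccentricities $0<e<1$, arXiv:2612.23487.
\bibitem{MV} E.~Maderna, A.~Venturelli, Viscosity solutions and hyperbolic
motions: a new PDE method for the $N$-body problem, \emph{Ann. of Math.} 192
(2020), 499--550.
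\bibitem{MS} C.~Marchal, D.~G.~Saari, On the final evolution of the $n$-body
problem, \emph{J. Differential Equations} 20 (1976), 150--186.
\bibitem{Mo} J.~Moser, \emph{Stable and Random Motions in Dynamical Systems},
Princeton University Press, 1973.
\bibitem{PT} D.~Polimeni, S.~Terracini, On the existence of minimal expansive
solutions to the $N$-body problem, arXiv:2310.06360.
\bibitem{Po} H.~Pollard, The behavior of gravitational systems, \emph{J. Math.
Mech.} 17 (1967), 601--611.
\bibitem{Sa} D.~G.~Saari, Expanding gravitational systems, \emph{Trans. Amer.
Math. Soc.} 156 (1971), 219--240.
\bibitem{SX} D.~G.~Saari, Z.~Xia, The existence of oscillatory and
superhyperbolic motion in Newtonian systems, \emph{J. Differential Equations}
82 (1989), 342--355.
\bibitem{Wu} Y.~Wu, Expansive solutions with prescribed asymptotics of the
classical $N$-body problem, arXiv:2606.11509.
\end{thebibliography}

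\end{document}
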